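# The limit experiment at the BBP phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the Le Cam limit of the experiment of observing the eigenvalues of a spiked random matrix when any fixed number of spikes lie within $O(N^{-1/3})$ of the phase transition. The limit is the same for the spiked Wigner model and for James's five classes of multivariate problems, and its likelihood ratio is explicit. Different critical spike values are contiguous. Optimal tests need only an arbitrarily slowly growing number of top eigenvalues, but no fixed number suffices. We also determine exactly which stochastic Airy operators can be distinguished almost surely by their spectra.

## 1. Introduction

How much do the eigenvalues of an $N\times N$ spiked matrix reveal about the spikes? Away from the Baik–Ben Arous–Péché threshold [BBP], the limit experiments are known.

* **Below the threshold**, the log likelihood ratio is asymptotically a linear statistic of all eigenvalues. This is due to Onatski, Moreira and Hallin [OMH], and to Johnstone and Onatski [JO] for one spike in each of the six models considered here.
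* **Above the threshold**, Dharmawansa, Johnstone and Onatski [DJO] proved for F-ratios that the experiment is locally asymptotically normal and that the outliers are asymptotically sufficient.

In the critical window, the best previous results that I know are the following.

* Bloemendal and Virág [BV] found the limit law of the top eigenvalues for the Gaussian and Wishart ensembles.
* Bykhovskaya, Gorin and Sodin [BGS] treated one critical spike in four models, including factor models and canonical correlations, and built confidence intervals from one eigenvalue. Their conjecture for several critical spikes [BGS, Remark 4.10] was proved for the additive Gaussian model in [LS] and [BWZ].
* Johnstone, Klochkov, Onatski and Pavlyshyn [JKOP] analysed the near-critical spherical free energy. It gives the log likelihood ratio against *no* spike, which diverges.
* Gaudreau Lamarre [GL] showed that the limiting spectrum determines $r+1/\beta$, where $r$ is the number of critical spikes. He asked what else it determines, and in particular whether it determines the spike values [GL, Question 1.1 and §1.4].

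These results do not compare two critical spike values. Theorem 1 below gives their likelihood ratio and the limit experiment, and proves the conjecture of [BGS] in all six models. Theorem 2 answers the question of [GL]. Theorem 3 gives the power envelope and the number of eigenvalues needed to reach it.

The key idea comes from [DJO]. One writes the likelihood as a contour integral passing just to the right of the top eigenvalue, so that the contribution of the bulk factors out and cancels between nearby spike values. At criticality no Laplace approximation applies, because infinitely many branch points contribute. We instead read the integral as a Fourier inversion formula and prove a matrix local limit theorem. Du and Huang [DH] use a related scalar representation for overlaps in the critical spherical spin glass.

## 2. Setting and results

### The models

Entries lie in $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$, with $\beta=1,2,4$. "Noise" means independent standard Gaussian entries with $E|x|^2=1$. The determinant of a Hermitian matrix is the product of its eigenvalues, and $n_+$ is its number of positive eigenvalues. The norm on measures is the total variation norm.

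Let $\Theta=\operatorname{diag}(\theta_1,\dots,\theta_k)$ with $k$ fixed, and put $\theta_i=0$ for $i>k$. We observe the eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ of one of the following matrices $X$, named as in [JO].

* **SMD.** $X=(\Theta\oplus0)+\Xi$, where $\Xi$ has density proportional to $e^{-\beta N\operatorname{tr}\Xi^2/4}$.
* **PCA and REG$_0$.** $X=ZZ^*/n$, where $Z$ is $N\times n$. In PCA, row $i$ of $Z$ is noise times $\sqrt{1+\theta_i}$. In REG$_0$ (the factor model), $Z$ is noise plus $\sqrt{n\theta_i}$ in each entry $(i,i)$.
* **SigD, REG and CCA.** $X=\hat Z\Pi\hat Z^*$. Here $\hat Z$ is the Gram–Schmidt orthonormalization of the rows of an $N\times n$ matrix $Z$, and $\Pi$ is a projection of rank $n_1=n-n_2$.
  * In SigD and REG (the two F-ratios), $\Pi$ projects on the first $n_1$ coordinates. Those columns of $Z$ are as in PCA and REG$_0$ respectively, with sample size $n_1$. The other columns are noise.
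  * In CCA, $\Pi$ projects on the row space of an $n_1\times n$ noise matrix $Z'$. Row $i$ of $Z$ is $\sqrt{\theta_i}Z'_i+\sqrt{1-\theta_i}\,(\text{noise})$, with $\theta_i<1$.

For $\Theta=0$ the three groups are the Hermite, Laguerre and Jacobi ensembles. We assume that $N/n$ (Laguerre), or $N/n_1$ and $N/n_2$ (Jacobi), have limits in $(0,1)$.

| model | $\sigma(x)$ | $\kappa$ | $\mu$ | $\tau(\theta)$ |
|---|---|---|---|---|
| SMD | $1$ | $1$ | $0$ | $\theta$ |
| PCA, REG$_0$ | $x$ | $N/n$ | $1$ | $1+\theta$ |
| SigD, REG | $x(1-x)$ | $N/n$ | $n_1/n$ | $\mu(1+\theta)/(1+\mu\theta)$ |
| CCA | $x(1-x)$ | $N/n$ | $n_1/n$ | $\mu+(1-\mu)\theta$ |

Define $J$ (up to a constant), $\psi$ and $t_c$ by
$$J'(t)=\frac{t-\mu}{\kappa\sigma(t)},\qquad \psi(t)=t+\frac1{J'(t)},\qquad t_c=\mu+\sqrt{\frac{\kappa\sigma(\mu)}{1+\kappa\sigma''/2}} .$$
Then $\psi'(t_c)=0<\psi''(t_c)$. Put
$$\lambda_+=\psi(t_c),\quad g=J'(t_c),\quad \delta=\Big(\frac{2}{Ng^2\psi''(t_c)}\Big)^{1/3},\quad \varepsilon=\tfrac12\psi''(t_c)\delta^2 .$$
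Here $\lambda_+$ is the spectral edge and $\varepsilon\asymp N^{-2/3}$ is the usual Tracy–Widom scale. We will use
$$g=(\lambda_+-t_c)^{-1},\qquad J''(t_c)=g^2,\qquad Ng^2\varepsilon\delta=1. \tag{1}$$

Write $k=r+q$. The first $r$ spikes are critical:
$$\tau(\theta_i)=t_c+\delta w_i,\qquad W=\operatorname{diag}(w_1,\dots,w_r).$$
The other $q$ spikes are fixed and positive, and $\tau(\theta_i)-t_c$ has a nonzero limit for each of them. Let $q_+$ of these limits be positive. Let $P_{N,W}$ be the law of all $N$ eigenvalues, and set
$$a^N_j=(\lambda_{q_++j}-\lambda_+)/\varepsilon .$$
Sequences carry the product topology.

### The limit

Let $\mathcal A$ be the set of nonincreasing sequences $a$ with $\sum_j(1+a_j^2)^{-1}<\infty$ for which some real $c$ makes
$$m_a(\zeta)=c+\sum_j\Big(\frac1{\zeta-a_j}+\frac{a_j}{1+a_j^2}\Big)$$
satisfy $m_a(iy)+\sqrt{iy}\to0$ along $y=2^l\to\infty$. Such a $c$ is unique. Moving or deleting finitely many points preserves $\mathcal A$, and changes $m_a$ by the corresponding terms $1/(\zeta-a_j)$.

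With independent noise vectors $\gamma_j\in\mathbb F^r$, define
$$G_a(s)=m_a(s)I_r+\sum_j\frac{\gamma_j\gamma_j^*-I_r}{s-a_j}.$$
For $r=1$ this is the Airy–Green function of [BGS].

Define $Q_W$ by the recursion of [BGS, LS]. Start from the Airy$_\beta$ point process. For $i=1,\dots,r$, replace the current sequence $a$ by the solutions of the scalar equation $G_a(s)=-w_i$, using fresh noise. There is one solution above $a_1$ and one in each gap, so the points stay distinct. For Hermitian $W$, define $Q_W$ through the eigenvalues of $W$.

For fixed $a\in\mathcal A$ and $s>a_1$, the matrix $G_a(s)$ has a positive density $p_{a,s}$ (Lemma 5). Put
$$\ell_W(a)=\exp\Big\{\frac\beta2\operatorname{tr}\Big(sW-\frac{W^3}3\Big)\Big\}\,p_{a,s}(W),\qquad L(a)=\frac{\ell_{W'}(a)}{\ell_W(a)}. \tag{2}$$
Lemma 5 also shows that $L$ does not depend on $s$. For $r=1$, Fourier inversion gives
$$\ell_w(a)\propto e^{-\beta w^3/6}\int_{s+i\mathbb R}\exp\Big\{\frac\beta2\Big(w\zeta-\int_s^\zeta m_a\Big)\Big\}\,d\zeta .$$

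**Theorem 1.** In each of the six models, for all real diagonal $r\times r$ matrices $W,W'$:

(a) Under $P_{N,W}$, $a^N$ converges in law to $Q_W$, and $Q_W(\mathcal A)=1$.

(b) $Q_W$ and $Q_{W'}$ are mutually absolutely continuous, with $dQ_{W'}/dQ_W=L$.

(c) Under $P_{N,W}$,
$$\big(a^N,\;dP_{N,W'}/dP_{N,W}\big)\Rightarrow(a,L(a)),\qquad a\sim Q_W .$$
The sequences $P_{N,W}$ and $P_{N,W'}$ are mutually contiguous. On compact parameter sets, the experiments $(P_{N,W})$ converge to $(Q_W)$ in Le Cam distance.

For the next result, consider the stochastic Airy operators of [RRV, BV]. They are scalar with $\beta>0$, or vector-valued with $\beta\in\{1,2,4\}$. Each component has either a Dirichlet condition or a Robin condition $f_i'(0)=-w_if_i(0)$.

**Theorem 2.** The laws of the spectra of two such operators are mutually absolutely continuous if the operators have the same $\beta$ and the same number of Robin conditions. Otherwise they are mutually singular.

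**Theorem 3.** Let $W,W'$ have different spectra and let $0<\alpha<1$. Then $L$ has no atoms under $Q_W$. Choose $c_\alpha$ with $Q_W(L>c_\alpha)=\alpha$, and put $\pi=Q_{W'}(L>c_\alpha)<1$. Consider tests of $W$ against $W'$ with asymptotic level $\alpha$.

(a) The largest asymptotic power is $\pi$. For any $K_N\to\infty$, it is attained by tests using only $a_1^N,\dots,a^N_{K_N}$.

(b) Let $q=0$. For each fixed $K$ there is $\pi_K<\pi$ such that tests using only $\lambda_1,\dots,\lambda_K$ have asymptotic power at most $\pi_K$.

(c) No estimator of the ordered critical spikes has error $o_P(N^{-1/3})$ under both $P_{N,W}$ and $P_{N,W'}$.

### Results used

Besides the classical matrix densities and Jacobians [F] and Le Cam's theory [LC, V], we use four results. Only the first is needed for Theorems 1 and 3.

* **(A)** For $\Theta=0$, $a^N$ converges in law to the Airy$_\beta$ process, whose points are almost surely distinct [RRV, HM].
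* **(B)** In SMD, if $N^{1/3}(\theta_i-1)\to w_i\in[-\infty,\infty)$, then $-a^N$ converges in law to the spectrum of the stochastic Airy operator with these boundary parameters. The value $-\infty$ means Dirichlet [BV].
* **(C)** The Airy$_\beta$ points satisfy $a_j\sim-(3\pi j/2)^{2/3}$ almost surely. This follows from [LS, Corollary 2.3] and Borel–Cantelli.
* **(D)** There is a single function of the spectrum of a stochastic Airy operator that almost surely equals $1/\beta$ plus the number of Robin conditions [GL, Theorem 1.2].

**General $\beta$.** In SMD with $q=0$ and $r\le1$ we allow every $\beta>0$, taking $\Xi$ to be the tridiagonal model of [DE]. Then $|\gamma_j|^2$ denotes a Gamma variable with shape and rate $\beta/2$. The proofs apply unchanged because of two facts from [DE]. The spectral weights of $\Xi$ at $e_1$ are Dirichlet$(\beta/2,\dots,\beta/2)$ and independent of the eigenvalues. The weights of its lower minor, multiplied by $N\Xi_{12}^2$, are independent copies of $|\gamma_1|^2$.

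## 3. The edge limit

### 3.1 The spikes act through one corner

Write
$$X=\begin{pmatrix}T&B^*\\B&X_{22}\end{pmatrix},\qquad T\text{ of size }k\times k .$$
In every model $T$ has a density. The central limit theorem for the Gram matrices of the first $k$ rows gives
$$T=\tau(\Theta)+O_P(N^{-1/2})=\tau(\Theta)+o_P(\delta), \tag{3}$$
and for SMD this is immediate.

*The conditional law of $X$ given $T$ does not depend on $\Theta$.* This is clear for SMD. In the other models, condition on the first $k$ rows of $Z$ and on $\Pi$. The remaining rows are noise, so their law is invariant under the unitary group of $\mathbb F^n$. The orbit of the first $k$ rows of $Z$ (Laguerre), or of the first $k$ rows of $\hat Z$ together with $\Pi$ (Jacobi), is determined by $T$. The claim follows.

We can therefore read the conditional law from the null densities. For Laguerre and Jacobi these are proportional to
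$$(\det X)^{\frac\beta2(n-N+1)-1}e^{-\frac{\beta n}2\operatorname{tr}X},\qquad (\det X)^{\frac\beta2(n_1-N+1)-1}\det(I-X)^{\frac\beta2(n_2-N+1)-1}.$$
Change variables as follows.

* Hermite: $X'=X_{22}$ and $B=Y$.
* Laguerre: $X'=X_{22}-BT^{-1}B^*$ and $B=YT^{1/2}$.
* Jacobi: $X'=X_{22}-BT^{-1}B^*$ and $B=(I-X')^{1/2}Y\sigma(T)^{1/2}$.

In the last two cases $\det X=\det T\det X'$. For Laguerre, $\operatorname{tr}X=\operatorname{tr}T+\operatorname{tr}X'+\operatorname{tr}Y^*Y$. For Jacobi,
$$\det(I-X)=\det(I-T)\det(I-X')\det(I-Y^*Y).$$
So the densities factor, and $T,X',Y$ are independent. The matrix $X'$ is a null ensemble of size $N-k$, with degrees of freedom changed by at most $k$.

Let $\Gamma$ be an $(N-k)\times k$ noise matrix. Then $Y=\Gamma/\sqrt N$ for Hermite and $Y=\Gamma/\sqrt n$ for Laguerre. For Jacobi, $Y$ consists of $N-k$ rows of a uniform $k$-frame in $\mathbb F^{n_2}$, so $Y=n_2^{-1/2}\Gamma\,(I+O_P(N^{-1/2}))$.

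### 3.2 The Stieltjes transform at the edge

For a finite rescaled spectrum $b^N$, write
$$m_N(\zeta)=\sum_j\frac1{\zeta-b_j^N}-\varepsilon Ng .$$
Put
$$R(x)=\frac{x-\mu}\kappa+\sigma'(x),\qquad F(z,v)=\sigma(z)v^2-R(z)v+\frac1\kappa+\frac{\sigma''}2 .$$
Substitution gives $F(\psi(t),J'(t))=0$. Differentiating once and twice at $t_c$ gives
$$R(\lambda_+)=2g\sigma(\lambda_+),\qquad \partial_zF(\lambda_+,g)=-2\sigma(\lambda_+)g^4/\psi''(t_c). \tag{4}$$
By (1), for fixed $\zeta$ and uniformly in $m\in\mathbb C$,
$$\varepsilon^2N^2F\Big(\lambda_++\varepsilon\zeta,\;g+\frac m{\varepsilon N}\Big)=\sigma(\lambda_+)(m^2-\zeta)+o(1)(1+|m|^2). \tag{5}$$

The next lemma is a second-moment version of the loop equation method of [BMP].

**Lemma 1.** For the rescaled spectrum of $X'$, there is $C$ such that
$$\limsup_N E\big|m_N(iy)+\sqrt{iy}\big|\le C/y\qquad\text{for all }y\ge1. \tag{6}$$

*Proof.* The $M=N-k$ eigenvalues $x_j$ of $X'$ have density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_j\omega(x_j)$. Here $\sigma\omega'/\omega=-\beta N\tilde R/2$, where $\tilde R$ is affine with coefficients within $O(1/N)$ of those of $R$.

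Let $\zeta=iy$, $z=\lambda_++\varepsilon\zeta$ and $h(x)=\sigma(x)/(z-x)$. Integration by parts gives $E[\Psi\Phi]=-E\sum_jh(x_j)\partial_j\Phi$, where
$$\Psi=\sum_j\Big(h'+h\frac{\omega'}\omega\Big)(x_j)+\frac\beta2\sum_{i\ne j}\frac{h(x_i)-h(x_j)}{x_i-x_j}.$$
With $S_l=\sum_j(z-x_j)^{-l}$, this equals
$$\Psi=\frac\beta2\Big[\sigma(z)S_1^2-N\tilde R(z)S_1+NM\tilde R'-\frac{\sigma''}2M^2\Big]+\Big(1-\frac\beta2\Big)\Big[\sigma(z)S_2-\frac{\sigma''}2M\Big].$$
Write $m=m_N(\zeta)$. Since $\sum_j|\zeta-b_j^N|^{-2}=-\operatorname{Im}m/y$, equation (5) gives
$$\varepsilon^2\Psi=\tfrac\beta2\sigma(\lambda_+)(m^2-\zeta)+O(|m|/y)+o(1)(1+|m|^2).$$

Take $\Phi=\overline{m^2-\zeta}$. On the support of $\omega$ we have $|\sigma(x)|\le C(1+|z-x|)$. Hence
$$\varepsilon^2\sum_j|h(x_j)\partial_j\Phi|\le (Cy^{-2}+o(1))|m|^2 .$$
Let $\eta=\|m^2-\zeta\|_{L^2}$, so that $E|m|^2\le\eta+y$. We obtain
$$\eta^2\le C\eta\sqrt{\eta+y}/y+C(\eta+y)/y^2+o(1)(1+\eta^2).$$
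Thus $\limsup\eta\le Cy^{-1/2}$. Finally $\operatorname{Im}m<0$, so $|m-\sqrt\zeta|\ge\sqrt{y/2}$. Dividing gives (6). ∎

Say that $b^N\to b$ *regularly* if $b\in\mathcal A$, $b_j^N\to b_j$ for each $j$, and $m_N(i)\to m_b(i)$. In that case the tails of the series $-\operatorname{Im}m_N(i)=\sum_j(1+(b^N_j)^2)^{-1}$ are uniformly small. Consequently, off the points of $b$, $m_N\to m_b$ locally uniformly, and $(1/(s-b_j^N))_j\to(1/(s-b_j))_j$ in $\ell^2$.

**Lemma 2.** If $b^N\Rightarrow b$ and (6) holds, then $b^N\to b$ regularly almost surely under some coupling.

*Proof.* By (6), $m_N(i)$ is tight. Pass to a subsequence and a Skorokhod coupling on which $(b^N,m_N(i))$ converges. We have
$$m_N(\zeta)=\operatorname{Re}m_N(i)+\sum_j\frac{1+b_j^N\zeta}{\zeta-b_j^N}\cdot\frac1{1+(b_j^N)^2}.$$
So $m_N$ converges to
$$m(\zeta)=c-c'\zeta+\sum_j\Big(\frac1{\zeta-b_j}+\frac{b_j}{1+b_j^2}\Big),$$
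where $c'\ge0$ is the part of the mass $-\operatorname{Im}m_N(i)$ that escapes to $-\infty$.

By Fatou's lemma and (6), $m(iy)+\sqrt{iy}\to0$ almost surely along $y=2^l$. Since $-\operatorname{Im}m(iy)\ge c'y$, we get $c'=0$. Thus $b\in\mathcal A$ and $m=m_b$. This identifies every subsequential limit, so $(b^N,m_N(i))\Rightarrow(b,m_b(i))$. Apply Skorokhod's theorem again. ∎

**Lemma 3.** Let $a\in\mathcal A$, $s\notin a$ and $c_j=1/(s-a_j)$. Then $\sum c_j^2<\infty$ and $\sum c_j=\infty$. The characteristic function of $G_a(s)$ has no zeros and is bounded by $Ce^{-c\|\xi\|^{3/2}}$. Also $m_a(s)\to-\infty$ as $s\to+\infty$.

*Proof.* Taking imaginary parts in the definition of $\mathcal A$, and using monotonicity in $y$, we get
$$\sum_j\frac{y^2}{y^2+a_j^2}\ge cy^{3/2}\quad\text{for large }y. \tag{7}$$
The left side would be $O(y)$ if $\sum|c_j|$ were finite. So $\sum c_j=\infty$, and monotone convergence gives $m_a(s)\to-\infty$.

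For Hermitian $\xi$,
$$|Ee^{i\gamma^*\xi\gamma}|=\det(I+4\xi^2/\beta^2)^{-\beta/4}\le(1+4\|\xi\|^2/\beta^2)^{-\beta/4}. \tag{8}$$
Apply this to each $c_j\xi$. The product of the moduli is nonzero because $\sum c_j^2<\infty$. The upper bound follows from (7) and $\log(1+x)\ge x/(1+x)$. ∎

### 3.3 Convergence of the top eigenvalues

**Proposition 4.** Let $X$ have the null conditional law given $T$. Suppose that
$$T=(t_cI_r+\delta W)\oplus\operatorname{diag}(\tau(\theta_i))_{i>r}+o_P(\delta),$$
with $W$ Hermitian. Then $a^N\Rightarrow Q_W$. If $q=0$, the convergence is regular under some coupling.

*Proof.* By (A) and Lemmas 1 and 2, we may assume that the rescaled spectrum $b^N$ of $X'$ converges regularly to an Airy$_\beta$ process $b$. Take $s$ in a countable dense set that $b$ almost surely avoids, and let $z=\lambda_++\varepsilon s$.

Write $\Gamma$ in the eigenbasis of $X'$, using the same rows $\gamma_j^*$ for all $N$. By (1) and regular convergence,
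$$N^{-1}\Gamma^*(z-X')^{-1}\Gamma=gI+g^2\delta\,\big(G_b(s)+o_P(1)\big), \tag{9}$$
where $G_b$ is here $k\times k$.

We claim that
$$n_+(X-z)=n_+(X'-z)+n_+\Big(\varphi_z(T)+N^{-1}\Gamma^*(z-X')^{-1}\Gamma+o_P(\delta)\Big). \tag{10}$$
In the Hermite, Laguerre and Jacobi cases respectively, $\varphi_z(t)$ is
$$t-z,\qquad \frac{t-z}{\kappa z},\qquad \frac1{1-z}\Big(1+\frac{(1-\mu)(t-z)}{\kappa z(1-t)}\Big).$$

For Hermite, (10) is additivity of inertia under Schur complements. Otherwise $X=(0\oplus X')+CC^*$, where $C^*=(T^{1/2},\,T^{-1/2}B^*)$. The two Schur complements of $\begin{pmatrix}(0\oplus X')-z&C\\C^*&-I\end{pmatrix}$ give
$$n_+(X-z)=n_+(X'-z)+n_+\big(T/z-I+T^{-1/2}B^*(z-X')^{-1}BT^{-1/2}\big).$$
For Laguerre this is (10). For Jacobi, the last matrix is congruent to
$$z^{-1}(T-z)(I-T)^{-1}+Y^*Y+(1-z)Y^*(z-X')^{-1}Y .$$
Divide by $(1-z)N/n_2>0$ and use the description of $Y$ to get (10).

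In all three cases, substitution shows that
$$-\varphi_{\psi(t)}(t)\,J'(t)=\frac{1/\kappa+\sigma''/2}{\sigma(\psi(t))}.$$
So $-\varphi_{\psi(t)}(t)$ is the second root of $F(\psi(t),\cdot)$, and $J'(t)-\varphi_{\psi(t)}(t)=(R/\sigma)(\psi(t))$. Evaluating and differentiating at $t_c$ gives
$$\varphi_{\lambda_+}(t_c)=-g,\qquad \varphi_{\lambda_+}'(t_c)=g^2 .$$

Since $\varphi_{\lambda_+}$ is strictly increasing, the last matrix in (10), divided by $g^2\delta$, is
$$(W\oplus\Delta_N)+G_b(s)+o_P(1).$$
Here $\Delta_N$ is diagonal, with $q_+$ entries tending to $+\infty$ and the rest to $-\infty$. By Lemma 3, the upper $r\times r$ block of $G_b(s)$ has a density, so its sum with $W$ is almost surely invertible. One more Schur complement gives
$$n_+(X-z)-q_+\ \xrightarrow{P}\ \mathcal N(s):=\#\{j:b_j>s\}+n_+(W+G_b(s)), \tag{11}$$
with $G_b$ now $r\times r$.

By Lemma 3, $\mathcal N(s)\to0$ in probability as $s\to+\infty$. Clearly $\mathcal N(s)\to\infty$ as $s\to-\infty$. Hence each $a_j^N$ converges in probability to $\sup\{s:\mathcal N(s)\ge j\}$. The limit law depends only on $\beta$ and the spectrum of $W$.

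The counting functions of $X$ and $X'$ differ by at most $k$. Their functions $m_N$ therefore differ at $iy$ by at most $k\int|iy-x|^{-2}dx\le Ck/y$. So (6) holds for $X$, and for $q=0$ Lemma 2 gives regular convergence.

It remains to identify the limit, which we may do in SMD with $q=0$. For $r=1$, (11) counts the solutions of $G_b=-w$ above $s$. That argument used only the regular convergence for $X'$ and the independence of $\Gamma$ and $X'$. We can therefore repeat it, adding one spiked row and column at a time. This gives the recursion defining $Q_W$. ∎

By (3), this proves Theorem 1(a).

## 4. The likelihood ratio

Let $D$ be the real dimension of the space of $r\times r$ Hermitian matrices.

**Lemma 5.** Let $a\in\mathcal A$ and $s>a_1$. The density $p_{a,s}$ is bounded, real analytic, invariant under unitary conjugation, and strictly positive. For $s'>a_1$,
$$p_{a,s'}(W)\propto e^{-\beta(s'-s)\operatorname{tr}W/2}\,p_{a,s}(W).$$

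*Proof.* Boundedness and analyticity follow from Lemma 3. Invariance is clear.

For positivity, take $K$ so large that the sum of the first $K$ terms of $G_a(s)$ has a continuous density, using (8). It suffices to show that $\sum_{j>K}c_j(\gamma_j\gamma_j^*-I)$ has full support. Let $H$ be Hermitian. For large $K'$, the matrix $H+\sum_{K<j\le K'}c_jI$ is positive definite, so it lies in the support of $\sum_{K<j\le K'}c_j\gamma_j\gamma_j^*$. The independent remainder over $j>K'$ tends to zero in $L^2$. So every neighbourhood of $H$ has positive probability.

For the last claim, let $c_j'=1/(s'-a_j)$. Tilting by $\exp(-\beta(s'-s)c_j|\gamma_j|^2/2)$ turns the law of $c_j\gamma_j\gamma_j^*$ into that of $c'_j\gamma_j\gamma_j^*$. Thus the identity holds for the series truncated at $K$, up to the scalar shift
$$m_a(s)-m_a(s')-\sum_{j\le K}(c_j-c_j'),$$
which tends to zero. By (8), the truncated densities converge uniformly. ∎

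**Lemma 6 (local limit theorem).** Let deterministic $N$-point configurations $a^N$ converge regularly to $a$. Let $s>a_1$ and $c_j^N=1/(s-a_j^N)$. Then the joint density $f_N$ of
$$G_N=\sum_{j\le N}c_j^N\gamma_j\gamma_j^*-\varepsilon NgI,\qquad H_N=N^{-1/2}\sum_{j\le N}(\gamma_j\gamma_j^*-I)$$
converges uniformly to the product of $p_{a,s}$ and a fixed nondegenerate Gaussian density.

*Proof.* We have $G_N=m_N(s)I+\sum c_j^N(\gamma_j\gamma_j^*-I)\to G_a(s)$ in $L^2$. This limit is approximated by functions of finitely many $\gamma_j$, whose effect on $H_N$ vanishes. With the central limit theorem, the joint characteristic functions converge pointwise to the stated product. It remains to dominate them.

At frequency $(\xi,\eta)$, put $u=\|\xi\|$ and $v=\|\eta\|$. By (8), the modulus is at most
$$\prod_{j\le N}\Big(1+\frac4{\beta^2}\big(c_j^Nu-v/\sqrt N\big)^2\Big)^{-\beta/4}. \tag{12}$$

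Choose $K$ indices at which the limits $c_j$ are distinct. For large $N$, all but at most one of them satisfy $|c_j^Nu-v/\sqrt N|\ge cu$. So (12) is at most $C(1+u)^{-\beta(K-1)/2}$.

Next, $c^N$ is nonincreasing and bounded in $\ell^2$, so $c_j^N\le C_0/\sqrt N$ for $j\ge N/2$. If $v\ge2C_0u$, these indices bound (12) by
$$\big(1+v^2/(\beta^2N)\big)^{-\beta N/8}\le C(1+v)^{-\beta K/4}\qquad(N\ge K).$$

Together these give the bound $C(1+u+v)^{-\beta K/4}$ for all $u,v$. It is integrable when $\beta K>8D$. Fourier inversion finishes the proof. ∎

### Proof of Theorem 1(b) and (c)

**Step 1: an exact formula.** Assume $q=0$ until Step 4. Let $P^{\rm null}$ be the law of $\Lambda=\operatorname{diag}(\lambda_j)$ for $\Theta=0$, and let $P^t$ be its conditional law given $T=t$.

Under the null, $T=V^*\Lambda V$, where $V$ is a uniform $r$-frame independent of $\Lambda$. Let $\rho_\Lambda$ be the density of $T$ given $\Lambda$. By §3.1, the unconditional density of $T$ is
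$$\rho(t)\propto e^{-\frac{\beta N}2\operatorname{tr}J(t)}\det\sigma(t)^{-D/r}.$$
Bayes' formula gives $dP^t/dP^{\rm null}=\rho_\Lambda(t)/\rho(t)$ for almost every $t$. We use only such $t$.

Let $z=\lambda_++\varepsilon s>\lambda_1$, and let $\Gamma$ be $N\times r$ noise. Write $(z-\Lambda)^{-1/2}\Gamma=VA^{1/2}$ in polar form. In these coordinates Lebesgue measure is proportional to $(\det A)^{\beta N/2-D/r}dA\,dV$, and
$$A=\Gamma^*(z-\Lambda)^{-1}\Gamma,\qquad \Gamma^*\Gamma=A^{1/2}(z-V^*\Lambda V)A^{1/2}.$$
The map $t\mapsto A^{1/2}(z-t)A^{1/2}$ has Jacobian $(\det A)^{D/r}$. Hence the density of $(A,\Gamma^*\Gamma)$ at the point $(A,A^{1/2}(z-t)A^{1/2})$ is
$$C_N\det(z-\Lambda)^{\beta r/2}\,e^{-\frac\beta2\operatorname{tr}A^{1/2}(z-t)A^{1/2}}\,(\det A)^{\beta N/2-2D/r}\,\rho_\Lambda(t).$$
For large $N$ and distinct $\lambda_j$, (12) is integrable. So this density, and hence $\rho_\Lambda$, exists and is continuous.

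Now set $A=N(z-t)^{-1}$, which makes the second coordinate $NI$. In the notation of Lemma 6,
$$\frac{dP^t}{dP^{\rm null}}=C_N'\prod_j(s-a_j^N)^{-\beta r/2}\;e^{\frac{\beta N}2\operatorname{tr}[J(t)+\log(z-t)]}\;\frac{\det\sigma(t)^{D/r}}{\det(z-t)^{2D/r}}\;f_N\Big(\varepsilon N\big[(z-t)^{-1}-g\big],0\Big).$$

**Step 2: the bulk cancels.** Let $t_N=t_cI+\delta(W+o(1))$. By (1), the first argument of $f_N$ tends to $W$. For scalar $t=t_c+\delta w$, uniformly for bounded $w$,
$$N\delta\,\frac d{dt}\big[J(t)+\log(z-t)\big]=N\delta\,\frac{z-\psi(t)}{(\psi(t)-t)(z-t)}\longrightarrow s-w^2 .$$
Integrate this and apply Lemma 6. Whenever $a^N\to a$ regularly and $s>a_1$,
$$\frac{dP^{t_N}}{dP^{\rm null}}=C_N(s)\prod_j(s-a_j^N)^{-\beta r/2}\,\big(\ell_W(a)+o(1)\big). \tag{13}$$
Neither $C_N(s)$ nor the product depends on $t_N$.

Let $t_N'=t_cI+\delta(W'+o(1))$. By Proposition 4 and (13), under $P^{t_N}$,
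$$\big(a^N,dP^{t_N'}/dP^{t_N}\big)\Rightarrow(a,L(a)).$$
Since $L>0$, Le Cam's first lemma shows that $P^{t_N}$ is contiguous to $P^{t_N'}$. By symmetry the contiguity is mutual. Le Cam's third lemma and Proposition 4 now give $Q_{W'}=L\,Q_W$. This proves (b).

The likelihood ratios are uniformly integrable by contiguity. So, with $P=P^{t_N}$ and $P'=P^{t_N'}$,
$$\limsup_N\|P'-h(a^N)P\|\le E_{Q_W}|L-h|\qquad\text{for all bounded continuous }h. \tag{14}$$
Conversely, (14) and $a^N\Rightarrow Q_W$ imply the joint convergence in (c), since $h$ can approximate $L$ in $L^1(Q_W)$.

**Step 3: removing the conditioning.** Taking $W'=W$ gives $\|P^{t_N}-P^{t_N'}\|\to0$. This holds for every sequence $t_N'=t_N+o(\delta)$, so it holds uniformly on $\|t'-t_N\|\le N^{-2/5}$.

By §3.1, $P_{N,W}$ is the mixture of the $P^t$ over the law of $T$. By (3),
$$\|P_{N,W_N}-P^{t_N}\|\to0\qquad\text{whenever }W_N\to W. \tag{15}$$
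So (14) holds for $P=P_{N,W}$ and $P'=P_{N,W'}$. It also follows that $\|P_{N,W_N}-P_{N,W}\|\to0$.

**Step 4: noncritical spikes.** Delete the $q$ rows carrying these spikes, and in SMD also the corresponding columns. Let $\Lambda^\circ$ be the resulting spectrum and $P^\circ_{N,W}$ its law. This is a model with $q=0$, dimension $N-q$ and parameter $W+o(1)$, so Step 3 applies to it.

We claim that there are Markov kernels $\mathcal K_N$, not depending on $W$, such that
$$\|P_{N,W_N}-\mathcal K_NP^\circ_{N,W_N}\|\to0\qquad\text{for bounded }W_N. \tag{16}$$
In SMD this holds with equality, since the deleted columns are independent of the remaining matrix and isotropic.

Each other model is conditionally a REG$_0$ or REG model whose first $k$ rows have a mean matrix $M$. For PCA and SigD, write the rows as signal plus noise and condition on the signal. For CCA, condition on $Z'$ and rescale the rows. In every case $MM^*=\Omega^{1/2}S\,\Omega^{1/2}$. Here $\Omega=\Theta$, or $\Theta(I-\Theta)^{-1}$ for CCA, and $S$ is either a $k\times k$ Wishart matrix with $n$ or $n_1$ degrees of freedom or its mean. The conditional spectral law depends only on the singular values of $M$.

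The critical and noncritical diagonal blocks $M_{11},M_{22}$ of $MM^*$ are independent. Replace $M$ by the matrix with row blocks $M_{11}^{1/2}V_1^*$ and $M_{22}^{1/2}V_2^*$, where $V_1,V_2$ are independent uniform frames in $\mathbb F^n$ (Laguerre) or $\mathbb F^{n_1}$ (Jacobi).

The diagonal blocks of $MM^*$ are unchanged, and their spectra are separated by a gap of order $N$. The off-diagonal block is $O_P(\sqrt N)$ both before and after. So the eigenvalues of $MM^*$ move by $O_P(1)$, and the singular values of $M$ by $O_P(N^{-1/2})$. A shift of that size in a Gaussian mean costs $o(1)$ in total variation.

After the replacement, the $q$ noncritical rows are independent of the other rows. Their law does not depend on $W$. It is invariant under all unitary maps (Laguerre), or under those commuting with $\Pi$ (Jacobi). So the conditional law of the spectrum given the other rows depends only on $\Lambda^\circ$. This proves (16).

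Now observe both $\Lambda^\circ$ and $\Lambda\sim\mathcal K_N(\Lambda^\circ,\cdot)$. The likelihood ratio of the pair is that of $\Lambda^\circ$; call it $L_N^\circ$. Under $W$, take a subsequential limit $(a,L^\circ)$ of $(a^N(\Lambda),L_N^\circ)$.

By Step 3, $L^\circ$ has the same law as $L(a)$. By parts (a) and (b) and the third lemma, $E[L^\circ\mid a]=L(a)$. Equality then holds in Jensen's inequality for the square root, which forces $L^\circ=L(a)$. So (14) holds for the pair. Forgetting $\Lambda^\circ$ cannot increase the norm, so by (16) it holds for $P_{N,W}$ and $P_{N,W'}$. Equation (16) also gives $\|P_{N,W_N}-P_{N,W}\|\to0$ when $W_N\to W$.

**Step 5: Le Cam distance.** By (14), the likelihood ratios converge jointly for finitely many $W'$. On finite parameter sets this is convergence in Le Cam distance [LC]. The maps $W\mapsto P_{N,W}$ are asymptotically equicontinuous in total variation, and $W\mapsto Q_W$ is continuous by (2) and Scheffé's lemma. Finite nets therefore extend the convergence to compact sets. ∎

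## 5. Proofs of Theorems 2 and 3

Both proofs use the conditional law of finitely many points given the rest.

**Lemma 7.** Fix $K$. Under $Q_W$, given $b=(a_j)_{j>K}$, the vector $(a_1,\dots,a_K)$ has a positive density on $\{x_1>\dots>x_K>a_{K+1}\}$. On $\{x_1<s\}$ this density is proportional to
$$\prod_{i<j}(x_i-x_j)^\beta\;\prod_{i}e^{\beta u(x_i)}(s-x_i)^{-\beta r/2}\;p_{(x,b),s}(W),\qquad u'=m_b. \tag{17}$$
For $r=0$ the last factor is omitted. If $q=0$, the law of $(a_1^N,\dots,a_K^N)$ under $P_{N,W}$ converges in total variation.

*Proof.* By (15) we may work under $P^{t_N}$, or under $P^{\rm null}$ if $r=0$. Use a coupling with regular convergence. Fix $v<v'<s$, neither an atom of any $a_j$, and let
$$\mathcal B=\{v\le x_K\le\dots\le x_1\le v'\}.$$
On the event $a_{K+1}<v$, let $h_N$ be the conditional density of the top $K$ points, given the rest and given that they lie in $\mathcal B$. It is proportional to
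$$\prod_{i<j}(x_i-x_j)^\beta\prod_ie^{U_N(x_i)}\cdot\frac{dP^{t_N}}{dP^{\rm null}},\qquad U_N(x)=\log\omega(\lambda_++\varepsilon x)+\beta\sum_{j>K}\log(x-a_j^N),$$
where $\omega$ is the null weight. By (4) and $N\varepsilon^2\to0$,
$$U_N'(x)=\beta\Big(\sum_{j>K}\frac1{x-a_j^N}-\varepsilon Ng\Big)+o(1)\longrightarrow\beta m_b(x)$$
uniformly on $[v,v']$.

If $x^N\to x$ in $\mathcal B$, the configurations with top points $x^N$ converge regularly to $(x,b)$. So (13) holds uniformly on $\mathcal B$. Hence $h_N$ converges uniformly to $h$, the function (17) normalized on $\mathcal B$.

Resampling the top points from $h_N$ on the event $\{a_{K+1}^N<v,\ \text{top points}\in\mathcal B\}$ preserves the law of $a^N$. In the limit, resampling from $h$ preserves $Q_W$. Since $a_K>a_{K+1}$ almost surely, countably many choices of $v,v'$ give (17).

Finally, let $\mathcal E=\{v''\le a_{K+1}<v,\ \text{top points}\in\mathcal B\}$, with $v''$ not an atom, and let $\mathcal E_N$ be the same event for $a^N$. On $\mathcal E_N$ the top points have density $E[1_{\mathcal E_N}h_N]$, which converges in $L^1$ to $E[1_{\mathcal E}h]$. Finitely many disjoint events of this form have total probability arbitrarily close to one. This gives convergence in total variation. ∎

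### Proof of Theorem 2

By (B) and Theorem 1(a), the negative of the spectrum has law $Q_W$, where $W$ lists the Robin parameters. For equal $\beta$ and $r$, equivalence is Theorem 1(b). For equal $\beta$ and different $r$, singularity is (D).

Now let $Q,Q'$ have $\beta\ne\beta'$, and suppose that $\nu=Q\wedge Q'$ is nonzero. Let $R_j$ and $R_j'$ resample $a_j$ from its conditional law given the other points, under $Q$ and $Q'$ respectively.

With $f=d\nu/dQ$, we have $\nu R_j=E_Q[f\mid a_i,\ i\ne j]\,Q$. Since $f$ is an $L^1$ limit of functions of finitely many coordinates, $\|\nu R_j-\nu\|\to0$ as $j\to\infty$. The same holds for $R_j'$. Both kernels keep the other points fixed, so
$$\int\|R_j(a,\cdot)-R_j'(a,\cdot)\|\,d\nu(a)=\|\nu R_j-\nu R_j'\|\to0. \tag{18}$$

By (17), the conditional density of $a_j$ on $(a_{j+1},a_{j-1})$ under $Q$ is proportional to
$$e^{\beta u_j(x)}(s-x)^{-\beta r/2}p_{a[x],s}(W).$$
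Here $a[x]$ is $a$ with $a_j$ moved to $x$, and $u_j'=m_{a\setminus a_j}$. As $j\to\infty$, the last two factors are constant on the interval up to a factor $1+o(1)$. For $(s-x)^{-\beta r/2}$ this follows from (C) and interlacing. For the last factor it follows from (8) and Fourier inversion, since the coefficient being changed tends to zero. So, up to $o(1)$ in total variation, the two conditional densities are proportional to $e^{\beta u_j}$ and $e^{\beta'u_j}$.

We have $u_j''(x)=-\sum_{i\ne j}(x-a_i)^{-2}$. Let $x_*$ maximize $u_j$ on the interval, and put $\varrho=|u_j''(x_*)|^{-1/2}$. Every other point is at distance at least $\varrho$ from $x_*$. So the concave function $v(y)=u_j(x_*+\varrho y)-u_j(x_*)$ satisfies
$$v(0)=v'(0)=0,\qquad -4\le v''\le-4/9\ \text{ on }[-\tfrac12,\tfrac12].$$

By concavity, $\int e^{\beta v}$ and $\int e^{\beta'v}$ are bounded above and below, uniformly in $j$ and $a$. Moreover $|v|\le1/200$ on $[0,\frac1{20}]$, while $1/72\le|v|\le1/2$ on $[\frac14,\frac12]$. So both normalized densities are bounded below on these two intervals, and their ratio differs between the intervals by at least a fixed factor. Their total variation distance is therefore at least some $c(\beta,\beta')>0$. By Fatou's lemma this contradicts (18). ∎

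### Proof of Theorem 3

We first show that every group of $r$ points affects the likelihood ratio.

**Lemma 8.** Let $W,W'$ have different spectra, let $a\in\mathcal A$, and let $c>0$. If any $r$ points of $a$ vary while the rest stay fixed, then $L=c$ only on a Lebesgue-null set of positions.

*Proof.* Fix $s$ and consider positions $x_1,\dots,x_r<s$. Put $c_i=1/(s-x_i)$. Let $p$ be the density of Lemma 5 for the sequence with these points deleted. Then
$$p_{a,s}(W)=E\,p\Big(W-\sum_{i\le r}c_i\gamma_i\gamma_i^*\Big).$$
By invariance, the equation $L=c$ reads $E\,\Phi(\sum c_i\gamma_i\gamma_i^*)=0$, where
$$\Phi(H)=\int\big[p(UW'U^*-H)-c'\,p(UWU^*-H)\big]\,dU .$$
Here $dU$ is Haar measure, and $c'>0$ does not depend on the $x_i$.

The function $\Phi$ is bounded, analytic and invariant under conjugation. So the expectation equals the mean of $\Phi$ under the Wishart law with $r$ degrees of freedom and any covariance $\Sigma$ with eigenvalues $c_i$. Up to a positive factor, this is the Laplace transform of $\Phi(H)(\det H)^{\beta/2-1}$ on the positive cone, evaluated at $\beta\Sigma^{-1}/2$.

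Suppose it vanishes on a set of $(c_i)$ of positive measure. By analyticity it vanishes for all $\Sigma>0$. Then $\Phi=0$ on the positive cone, and hence everywhere. The Fourier transform of $p$ has no zeros by Lemma 3. So the laws of $UW'U^*$ and $UWU^*$ are proportional, which is impossible when the spectra differ. ∎

Lemmas 7 and 8 show that $L$ has no atoms. Equivalence of $Q_W$ and $Q_{W'}$ gives $\pi<1$.

*Part (a).* Let $L_N=dP_{N,W'}/dP_{N,W}$. A test of asymptotic level $\alpha$ has power at most
$$c_\alpha\alpha+E_{P_{N,W}}(L_N-c_\alpha)_++o(1).$$
By Theorem 1(c) and uniform integrability, this tends to $\pi$.

Conversely, choose bounded continuous functions $h_l$ of finitely many coordinates with $h_l\to L$ in $L^1(Q_W)$. Consider the tests $1\{h_l(a^N)>c_\alpha\}$. Since $L$ has no atoms, their size and power tend to $\alpha$ and $\pi$ as $N\to\infty$ and then $l\to\infty$. Let $l=l_N$ grow slowly enough.

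*Part (b).* By Lemma 7, the laws of the top $K$ points converge in total variation under both hypotheses. So the asymptotic power is at most the power $\pi_K$ of a most powerful level-$\alpha$ test $\chi(a_1,\dots,a_K)$ in the limit experiment.

Suppose that $\pi_K=\pi$. By the Neyman–Pearson lemma, almost surely $\chi=1$ on $\{L>c_\alpha\}$ and $\chi=0$ on $\{L<c_\alpha\}$.

Take $K'\ge K+r$ and fix a typical tail $(a_j)_{j>K'}$. Let
$$O=\{x\in\mathbb R^K:\ x_1>\dots>x_K>a_{K'+1}\}.$$
Let $O_\pm$ be the set of $x\in O$ such that $\pm(L-c_\alpha)>0$ for some strictly ordered choice of the intermediate points $a_{K+1},\dots,a_{K'}$.

These sets are open, because $L$ is continuous in finitely many points. They cover $O$ by Lemma 8. By Lemma 7, $\chi=1$ almost everywhere on $O_+$ and $\chi=0$ almost everywhere on $O_-$, so the two sets are disjoint. Since $O$ is connected, $\chi$ is almost everywhere $0$ on $O$ or almost everywhere $1$ on $O$.

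Let $K'\to\infty$, so that $a_{K'+1}\to-\infty$. Then $\chi=0$ almost surely or $\chi=1$ almost surely. Neither is a most powerful test of level $\alpha\in(0,1)$. Hence $\pi_K<\pi$.

*Part (c).* Such an estimator would give a test of $W$ against $W'$ with both errors tending to zero. This contradicts contiguity. ∎
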